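\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\def\ve{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[The Neumann problem on convex domains]{The Neumann problem for the Monge--Amp\`ere equation without uniform convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global $C^2$ estimates and classical solvability for the Monge--Amp\`ere equation with a strictly monotone Neumann condition on every smooth bounded convex domain, in all dimensions. This removes the uniform convexity assumed by Lions, Trudinger and Urbas. Convexity is necessary, and for $n\ge4$ the strict monotonicity cannot be dropped.
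\end{abstract}

\maketitle

\section{Introduction}

Let $\Om\subset\R^n$, $n\ge2$, be a bounded domain with smooth boundary and inward unit normal $\nu$. We consider convex solutions of
\begin{equation}\label{eq:main}
\begin{cases}
\det D^2u=f(x,u,Du)&\text{in }\Om,\\
u_\nu=\varphi(x,u)&\text{on }\pa\Om,
\end{cases}
\end{equation}
where $f(x,z,p)>0$ and $\varphi(x,z)$ are smooth on $\Ob\times\R\times\R^n$ and $\Ob\times\R$, respectively, and
\begin{equation}\label{eq:hyp}
\varphi_z\ge a>0\ \text{ on }\pa\Om\times\R,\qquad f^{1/n}\text{ is convex in }p.
\end{equation}
The second condition holds if $f$ does not depend on $p$. It also holds for the prescribed Gauss curvature equation, in which $f=K(x)(1+|p|^2)^{(n+2)/2}$.

Lions--Trudinger--Urbas \cite{LTU} solved \eqref{eq:main} when $\Om$ is uniformly convex, that is, when all principal curvatures of $\pa\Om$ are positive. Their theorem was extended to oblique conditions by Urbas \cite{U1,U2} and Li \cite{Li}, to Hessian equations by Ma--Qiu \cite{MQ}, and to augmented equations by Jiang--Trudinger--Xiang \cite{JTX}. Recently Lyu \cite{Ly} obtained global $W^{2,p}$ and $C^{2,\alpha}$ estimates for continuous and H\"older densities, again on uniformly convex domains. Generalized solutions were constructed by Wang \cite{W} and by Jian--Tu. For $n\ge3$, the boundary regularity results of Jian--Tu assume a bound for the second derivatives of $u$ along $\pa\Om$; see the account in \cite{Ly}. For the second boundary value problem, Chen--Liu--Wang \cite{CLW} showed that uniform convexity can be replaced by convexity. To our knowledge, the same question for the Neumann problem has remained open.

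Our first result allows the curvatures to vanish in an arbitrary way. In particular, $\pa\Om$ may contain segments and flat pieces.

\begin{thm}\label{thm:estimate}
Let $\Om$ be convex and assume \eqref{eq:hyp}. Then every convex solution $u\in C^4(\Ob)$ of \eqref{eq:main} satisfies
\[
\sup_{\Om}\big(|Du|+|D^2u|\big)\le C,
\]
where $C$ depends only on $n$, $\Om$, $a$, $\sup|u|$, and the $C^2$ norms of $\log f$ and $\varphi$ on bounded sets.
\end{thm}

Let $d$ be the distance to $\pa\Om$ and $w=Du\cdot Dd-\varphi(x,u)$. In \cite{LTU}, uniform convexity provides a barrier for $w$, and hence a bound for $u_{\nu\nu}$. We replace this barrier by an idea that Chen--Wei \cite{CW1,CW2} used for the $\sigma_2$ curvature equation with nonnegative boundary mean curvature. They apply the maximum principle to a convex function of $w$, namely $w+w^{7/5}$, minus a large multiple of $d$. The resulting term quadratic in $Dw$ has size $u_{\nu\nu}$, and it compensates for the missing curvature.

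For $\sigma_2$ the linearized coefficients are linear in the Hessian, so in \cite{CW2} it is enough to dominate the tangential second derivatives by $\sup u_{\nu\nu}$. For the determinant these coefficients have degree $n-1$. To use the idea when $n\ge3$, we therefore need a tangential bound that does not involve $u_{\nu\nu}$ at all. This is the main work of the paper, and it has two new ingredients. First, the Neumann condition restricts how thin a section of $u$ can be when it reaches the boundary. This gives, roughly, $u_{\nu\nu}\le C/d$. Second, for $\tau$ tangent to a level set of $d$, we apply the maximum principle to
\[
\min_{s\in\R}\Big\{D^2u(\tau+s\nu,\tau+s\nu)+\frac{ms^2}{d}\Big\}
\]
in place of $u_{\tau\tau}$, with a suitable constant $m$. The penalty absorbs the mixed derivative $u_{\nu\tau}$ produced by the variation of the boundary curvature. The weight $1/d$ comes from Krylov's weak interior estimates \cite{Kr,ITW}, where one maximizes over directions.

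For existence we use the structure condition of \cite{LTU}: for each $z\in\R$ there are $g\in L^1(\Om)$ and a positive $h\in L^1_{\rm loc}(\R^n)$ such that
\begin{equation}\label{eq:structure}
f(x,z,p)\,h(p)\le g(x),\qquad \int_\Om g<\int_{\R^n}h .
\end{equation}
This is automatic if $f$ does not depend on $p$. For the Gauss curvature equation it holds when $\int_\Om K$ is less than the volume of the unit ball, which is also necessary for a solution in $C^2(\Ob)$.

\begin{thm}\label{thm:existence}
Let $\Om$ be convex. Assume \eqref{eq:hyp}, \eqref{eq:structure} and $f_z\ge0$. Then \eqref{eq:main} has a unique convex solution $u\in C^\infty(\Ob)$.
\end{thm}

On uniformly convex domains, \cite{LTU} also solves the problem $u_\nu=\varphi(x)+\mu$ with an unknown constant $\mu$. The next result shows that this does not extend to all convex domains. It also shows that the class of domains in Theorem \ref{thm:existence} is optimal.

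\begin{thm}\label{thm:sharp}
{\rm(i)} If $\Om$ is not convex, there is $\varphi\in C^\infty(\pa\Om)$ such that
\[
\det D^2u=1\ \text{ in }\Om,\qquad u_\nu=u+\varphi(x)\ \text{ on }\pa\Om
\]
has no solution $u\in C^2(\Ob)$ with $D^2u>0$.

{\rm(ii)} Let $n\ge4$ and let $\Om$ be convex. Suppose that $\pa\Om$ coincides with the planes $\{x_n=\pm1\}$ near the points $\pm e_n$. Then there is $\varphi\in C^\infty(\pa\Om)$ such that
\[
\det D^2u=1\ \text{ in }\Om,\qquad u_\nu=\varphi(x)+\mu\ \text{ on }\pa\Om
\]
has no convex solution $u\in C^2(\Ob)$ for any $\mu\in\R$.
\end{thm}

Thus the problem $\det D^2u=f(x)$, $u_\nu=u+\varphi(x)$ is classically solvable for all smooth $f>0$ and $\varphi$ if and only if $\Om$ is convex.

\begin{convention}
Repeated indices are summed. We write $u_{XY}=u_{ij}X^iY^j$, also when $X,Y$ are vector fields. The positive constants $c,C$ and the bounds in $O(\cdot)$ depend only on the quantities listed in Theorem \ref{thm:estimate}.
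\end{convention}

Section \ref{Sect2} contains the proof of Theorem \ref{thm:estimate}. After some preliminary inequalities in Subsection \ref{Sub:prelim}, we prove the weighted bound for $u_{\nu\nu}$ in Subsection \ref{Sub:weighted}, the tangential bound in Subsection \ref{Sub:tangential}, and the double normal bound in Subsection \ref{Sub:normal}. Theorems \ref{thm:existence} and \ref{thm:sharp} are proved in Section \ref{Sect3}.

\section{The global $C^2$-estimate on convex domains}\label{Sect2}

In this section $\Om$ and $u$ are as in Theorem \ref{thm:estimate}, and we may assume $a\le1$. Fix $R>0$ such that the ball $B_R(y+R\nu(y))$ lies in $\Om$ for every $y\in\pa\Om$. Comparing $u$ on this ball with its tangent plane at $y$ gives
\[
R\big(u_\nu(y)+|Du(y)|\big)\le 2\sup|u| .
\]
The gradient of a convex function has its largest norm on the boundary. Hence
\begin{equation}\label{eq:C1}
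|Du|\le C,\qquad c\le\det D^2u\le C\qquad\text{in }\Ob .
\end{equation}

The function $d$ is concave, and it is smooth on the strip $\Om_{d_0}:=\{x\in\Ob:d\le d_0\}$ for small $d_0$. In this strip we put
\[
\nu=Dd,\qquad H=-D^2d\ge0,
\]
so that $H\nu=0$. We extend $\nu$ smoothly to $\Ob$. Let $\lambda(x)$ be the largest eigenvalue of $D^2u(x)$, and in $\Om_{d_0}$ let
\[
T(x)=\max\{u_{\tau\tau}(x):\tau\perp\nu,\ |\tau|=1\}.
\]
Since $D^2u>0$, we have $\lambda\le T+u_{\nu\nu}$.

Let $(u^{ij})=(D^2u)^{-1}$, $\psi=\log f$ and $b=D_p\psi(x,u,Du)$. We use the notation
\begin{gather*}
L=u^{ij}\pa_{ij}-b^k\pa_k,\qquad \langle p,q\rangle_u=u^{ij}p_iq_j,\qquad |p|_u^2=\langle p,p\rangle_u,\\
\cF=\sum_iu^{ii},\qquad \cH=u^{ij}H_{ij},\qquad \cN=|\nu|_u^2 .
\end{gather*}
Then $\cF\ge c$, $0\le\cH\le C\cF$ and $Ld=-\cH+O(1)$. Differentiating the equation gives $Lu_k=O(1)$. Therefore $w=Du\cdot\nu-\varphi(x,u)$ satisfies
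\begin{equation}\label{eq:w}
Dw=D^2u\,\nu+O(1),\qquad |L(Du\cdot\nu)|+|Lw|\le C\cF .
\end{equation}
On $\pa\Om$ we have $w=0$, so $w_\tau=0$ and $w_{\tau\tau}=-H(\tau,\tau)w_\nu$ for every unit tangent vector $\tau$. That is, on $\pa\Om$,
\begin{equation}\label{eq:bdry}
u_{\nu\tau}=O(1),\qquad
u_{\tau\tau\nu}=\varphi_zu_{\tau\tau}+2D^2u(\tau,H\tau)-H(\tau,\tau)u_{\nu\nu}+O(1).
\end{equation}

\subsection{Preliminary inequalities}\label{Sub:prelim}

\begin{lemma}\label{lem:geometry}
In $\Om_{d_0}$, for every vector $Y$ and every unit vector $\tau\perp\nu$,
\[
|HY|_u^2\le H(Y,Y)\,\cH,\qquad |u^{ij}d_{ijk}\tau^k|\le C\sqrt{\cH\cF}.
\]
\end{lemma}

\begin{proof}
Let $e$ be a fixed unit vector. Since $H\ge0$, we have $H(Y,e)^2\le H(Y,Y)H(e,e)$. On each closed hypersurface $\{d=\text{const}\}$, the function $H(e,e)=-d_{ee}$ is nonnegative and has uniformly bounded intrinsic Hessian. Taylor's formula along geodesics gives Glaeser's inequality \cite{Gl}, $|d_{ee\tau}|^2\le CH(e,e)$. Apply these two inequalities to the eigenvectors of $(u^{ij})$, sum, and use the Cauchy--Schwarz inequality.
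\end{proof}

The next lemma is an infinitesimal form of the affine invariance of the determinant.

\begin{lemma}\label{lem:affine}
Let $X$ be a $C^2$ vector field and $Y=D^2u\,X$. At any point where $|X|\le2$,
\[
L(u_{XX})\ge 2Y\cdot LX-2\tr\big((DX)^2\big)-C(1+|Y|)(1+|\dv X|).
\]
\end{lemma}

\begin{proof}
Put $A_{ij}=u_{ijk}X^k$ and $X^k_i=\pa_iX^k$. Differentiating $\log\det D^2u=\psi(x,u,Du)$ once gives $u^{ij}A_{ij}=b\cdot Y+O(1)$. Differentiating it twice, we find
\begin{align*}
L(u_{XX})={}&u^{ip}u^{jq}A_{ij}A_{pq}+4u^{ij}A_{jk}X^k_i+2u^{ij}u_{kl}X^k_iX^l_j\\
&+2Y\cdot LX+D^2_p\psi(Y,Y)+O(1+|Y|).
\end{align*}
With $E_{ij}=A_{ij}+u_{ik}X^k_j+u_{jk}X^k_i$, the first line on the right equals
\[
u^{ip}u^{jq}E_{ij}E_{pq}-2\tr\big((DX)^2\big).
\]
Moreover,
\[
u^{ip}u^{jq}E_{ij}E_{pq}\ge\frac1n(u^{ij}E_{ij})^2=\frac1n\big(b\cdot Y+2\dv X+O(1)\big)^2 .
\]
The convexity of $f^{1/n}$ in $p$ means that $D_p^2\psi(Y,Y)+\frac1n(b\cdot Y)^2\ge0$, and the lemma follows.
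\end{proof}

\begin{lemma}\label{lem:weight}
There are a function $\Phi\in C^3(\Ob)$ with $|\Phi|\le1$ and a constant $c_0\ge c$ such that
\begin{alignat}{2}
L\Phi-2|D\Phi|_u^2&\ge c_0(\cF+\Delta u)-C&\qquad&\text{in }\Om,\label{eq:Phi1}\\
\Phi_\nu&\ge c_0u_{\nu\nu}-a/4&&\text{on }\pa\Om.\label{eq:Phi2}
\end{alignat}
Furthermore, $\lambda\le C$ at every local maximum of $\log\lambda+\Phi$ in $\Om$.
\end{lemma}

\begin{proof}
Assume $0\in\Om$. Let $V=|Du|^2+A_1Du\cdot\nu+A_2|x|^2$ with $A_1=2\sup|Du|+1$. We have $L|Du|^2=2\Delta u+O(1)$ and $L|x|^2=2\cF+O(1)$. By \eqref{eq:w} we can fix $A_2$ so that $LV\ge\cF+\Delta u-C$. Also $|DV|_u^2\le C(\cF+\Delta u)$, and $V_\nu\ge u_{\nu\nu}-C$ on $\pa\Om$ by \eqref{eq:bdry}. We take $\Phi$ to be a small fixed multiple of $V$.

At an interior local maximum of $\log\lambda+\Phi$ with $\lambda\ge1$, let $\xi$ be a unit eigenvector for $\lambda$. Then $\log u_{\xi\xi}+\Phi$ also has a local maximum there. Lemma \ref{lem:affine} with $X\equiv\xi$ gives
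\[
0\ge-C-|D\Phi|_u^2+L\Phi\ge c_0\lambda-C.\qedhere
\]
\end{proof}

\subsection{A weighted bound for the normal second derivative}\label{Sub:weighted}

\begin{theorem}\label{thm:weighted}
After decreasing $d_0$, depending only on the data, we have
\[
u_{\nu\nu}\le\frac Cd+Cd\,T\qquad\text{in }\Om_{d_0}\cap\Om .
\]
\end{theorem}

\begin{proof}
Fix $x\in\Om_{d_0}\cap\Om$ and write $d=d(x)$. Let
\[
v(z)=u(z)-u(x)-Du(x)\cdot(z-x),\qquad t=\min_{\pa\Om}v=v(y_0)>0,
\]
where $y_0\in\pa\Om$, and let $S=\{v<t\}\subset\Om$. Then $v=t$ on $\pa S$. By \eqref{eq:C1} and the standard normalization of sections (John's lemma and Alexandrov's maximum principle, see \cite[Chapters 1 and 3]{Gu}), there is an invertible matrix $P$ such that, with $\|\xi\|=|P^{-1}\xi|$,
\begin{equation}\label{eq:John}
\{\|z-x\|<c_1\}\subset S\subset\{\|z-x\|<1\},\qquad ct^n\le(\det P)^2\le Ct^n ,
\end{equation}
where $c_1\ge c$. Since $v$ is convex and $|Dv|\le C$, it follows that
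\begin{equation}\label{eq:growth}
v(z)\ge t\|z-x\|\ \text{ if }\|z-x\|\ge1,\qquad t\|e\|\le C\ \text{ if }|e|=1 .
\end{equation}
In particular, $\|z-x\|\le2$ wherever $v\le2t$.

The function $\tilde v(\xi)=v(x+P\xi)/t$ solves
\[
\det D^2\tilde v=\frac{(\det P)^2}{t^n}\,
f\big(x+P\xi,\ u(x)+Du(x)\cdot P\xi+t\tilde v,\ Du(x)+tP^{-T}D\tilde v\big).
\]
Here $t$, $|P|$ and $t|P^{-1}|$ are bounded. So the logarithm of the right-hand side has bounded derivatives up to order two in $(\xi,\tilde v,D\tilde v)$ along the solution. Alexandrov's maximum principle bounds $|D\tilde v|$ on $\{\tilde v<\frac12\}$. Pogorelov's interior estimate \cite[Section 17.6]{GT} now gives $(\frac12-\tilde v)|D^2\tilde v|\le C$ on this set. At the origin this reads
\begin{equation}\label{eq:Pog}
u_{ee}(x)\le Ct\|e\|^2\qquad\text{for all }e\in\R^n .
\end{equation}

\emph{Step 1:} There is a point $y\in\pa\Om$ such that
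\begin{equation}\label{eq:y}
v(y)\le2t,\qquad v_\nu(y)\ge-\frac t4\|\nu(y)\|-\frac{C_1t}{d}.
\end{equation}

Let $\nu_0=\nu(y_0)$, so that $\nu_0\cdot(z-y_0)\ge0$ on $\Ob$. For $|P^Tp|\le t/4$ and $0\le s\le s_0$, let $y$ minimize
\[
v(z)-p\cdot(z-x)+s\,\nu_0\cdot(z-y_0)
\]
over $z\in\Ob$. Comparison with $z=y_0$ gives $v(y)\le\frac54t+\frac t4\|y-x\|$. Hence $v(y)\le2t$ by \eqref{eq:growth}.

Suppose that $y\in\Om$ for all such $(p,s)$. Then $Dv(\{v\le2t\})$ contains all the vectors $p-s\nu_0$. The image of these vectors under $P^T$ contains a cylinder of radius $t/4$ and length $s_0|P^T\nu_0|$, and $|P^T\nu_0|\ge\nu_0\cdot(x-y_0)\ge d$. Therefore
\[
\frac{c\,t^{n-1}s_0d}{|\det P|}\le\int_{\{v\le2t\}}\det D^2v\le C|\det P|,
\]
and $s_0\le Ct/d$ by \eqref{eq:John}. So for $s_0=C_1t/d$ with $C_1$ large, some minimizer $y$ lies on $\pa\Om$. At that point $v_\nu(y)\ge(p-s\nu_0)\cdot\nu(y)$, which is \eqref{eq:y}.

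\emph{Step 2:} With $e=\nu(y)$ and $N=\|e\|$, we have $tN^2\le C/d$.

If $Nd\le\max\{10,8C_1\}$, this follows from $tN\le C$. Otherwise put
\[
\theta=\frac{10}{Nd}<1,\qquad z=y+\theta(x-y).
\]
Then $v(z)\le2t$ and $\|z-x\|\le2$, and $d(z)\ge\theta d$ by the concavity of $d$. Choose $\ell>0$ such that $y'=z-\ell e\in\pa\Om$. Since $e\cdot(y'-y)\ge0$,
\[
10/N=\theta d\le \ell\le e\cdot(z-y)\le\theta\diam\Om .
\]
In particular $|y'-y|\le C\theta$. By \eqref{eq:growth}, $v(y')\ge t(\ell N-2)$. Convexity then gives
\[
-Dv(y')\cdot e\ge\frac{v(y')-v(z)}{\ell}\ge\frac{t(\ell N-4)}{\ell}\ge\frac{tN}2 .
\]
On the other hand, $\nu$ and $v_\nu=\varphi(\cdot,u)-Du(x)\cdot\nu$ are Lipschitz on $\pa\Om$ with constant $C$, and $|Dv|\le C$. Thus $Dv(y')\cdot e\ge v_\nu(y)-C\theta$. Together with \eqref{eq:y}, this yields
\[
\frac{tN}2\le\frac{tN}4+\frac{C_1t}d+C\theta\le\frac{3tN}8+\frac C{Nd},
\]
as required.

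\emph{Step 3:} We have $|e-\nu(x)|^2\le Cd$.

The affine function $l(z)=d+\nu(x)\cdot(z-x)$ is nonnegative on $\Ob$. By \eqref{eq:John}, the point $x-\frac{c_1}2(y-x)$ lies in $\Ob$, so $l(y)\le Cd$. The point $y+Re-R\nu(x)$ also lies in $\Ob$. Hence $R(1-e\cdot\nu(x))\le l(y)\le Cd$.

By \eqref{eq:Pog} and Steps 2 and 3, at $x$ we have
\[
u_{\nu\nu}\le2u_{ee}+2|e-\nu|^2\lambda\le\frac Cd+Cd\,(T+u_{\nu\nu}).
\]
For small $d_0$ the last term is absorbed on the left.
\end{proof}

\subsection{The tangential second derivatives}\label{Sub:tangential}

\begin{theorem}\label{thm:tangential}
There is $\delta>0$, depending only on the data, such that $T\le C$ in $\Om_\delta$.
\end{theorem}

\begin{proof}
Let $\ve>0$ be small, and set
\[
\delta=\ve^3,\qquad M=\max_{\Om_\delta}T,\qquad m=\ve M .
\]
We assume $M\ge\ve^{-8}$ and obtain a contradiction once $\ve$ is small in terms of the data. All constants below are independent of $\ve$ and $M$. By Theorem \ref{thm:weighted},
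\begin{equation}\label{eq:small}
d\,u_{\nu\nu}\le C+C\delta^2M\le C\ve^6M\le\ve m\qquad\text{in }\Om_\delta .
\end{equation}

For $x\in\Om_\delta$ and $\tau\perp\nu$, define two quadratic forms in $\tau$:
\[
\Theta(x,\tau)=u_{\tau\tau}-\frac{d\,u_{\nu\tau}^2}{m+d\,u_{\nu\nu}},\qquad
q(x,\tau)=|\tau|^2+2d\,H(\tau,\tau).
\]
Where $d>0$,
\begin{equation}\label{eq:min}
\Theta=\min_{s\in\R}\Big\{D^2u(\tau+s\nu,\tau+s\nu)+\frac{ms^2}d\Big\},
\end{equation}
and the minimum is attained at
\begin{equation}\label{eq:sigma}
s=d\,\sigma,\qquad \sigma:=-\frac{u_{\nu\tau}}{m+d\,u_{\nu\nu}} .
\end{equation}
Since $u_{\nu\tau}^2\le u_{\nu\nu}u_{\tau\tau}$,
\begin{equation}\label{eq:compare}
\Big(1-\frac{d\,u_{\nu\nu}}m\Big)u_{\tau\tau}\le\Theta\le u_{\tau\tau}.
\end{equation}

With $\Phi$ from Lemma \ref{lem:weight}, consider
\[
G(x,\tau)=\log\frac{\Theta(x,\tau)}{q(x,\tau)}+\Phi(x)+\chi(d),\qquad
\chi(d)=-\frac a2d+\frac{d^2}{\ve^2}.
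\]
Note that $-a/2\le\chi'\le0$ on $[0,\delta]$. Let $G$ attain its maximum over $x\in\Om_\delta$ and $0\ne\tau\perp\nu$ at $(x_1,\tau_1)$, with $|\tau_1|=1$. By \eqref{eq:small} and \eqref{eq:compare},
\begin{equation}\label{eq:size}
cM\le\Theta(x_1,\tau_1)\le M .
\end{equation}

Near $x_1$, let $\tau$ be the unit vector field in the direction of $\tau_1-(\tau_1\cdot\nu)\nu$. Its derivatives are bounded, and
\begin{equation}\label{eq:Dtau}
\pa_i\tau=(H\tau)_i\,\nu,\qquad\pa_\nu\tau=0\qquad\text{at }x_1 .
\end{equation}
Using this field, we regard $\Theta,q,s,\sigma$ and $G$ as functions of $x$. In Cases 1 and 2 all quantities are evaluated at $x_1$.

\vskip4pt
\emph{Case 1:} $x_1\in\pa\Om$.
\vskip4pt

Here $\Theta=u_{\tau\tau}$, and $\tau$ is an eigenvector of the restriction of $D^2u$ to the tangent space. Hence $D^2u(\tau,H\tau)=H(\tau,\tau)\Theta$. By \eqref{eq:bdry} and \eqref{eq:Dtau},
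\[
\Theta_\nu=u_{\tau\tau\nu}-\frac{u_{\nu\tau}^2}m\ge\big(a+2H(\tau,\tau)\big)\Theta-C(1+u_{\nu\nu}).
\]
Also $(\log q)_\nu=2H(\tau,\tau)$. With \eqref{eq:Phi2} and \eqref{eq:size} we obtain
\[
0\ge G_\nu\ge\frac a4+c_0u_{\nu\nu}-\frac{C(1+u_{\nu\nu})}M>0,
\]
a contradiction.

\vskip4pt
\emph{Case 2:} $0<d(x_1)<\delta$.
\vskip4pt

Let $X=\tau+s\nu$ with $s$ from \eqref{eq:sigma}. Let $Y=D^2u\,X$, and let $Y^\top$ be its component orthogonal to $\nu$. Then $\Theta=u_{XX}+ms^2/d$ near $x_1$. The minimality of $s$ in \eqref{eq:min} and the maximality of $\tau_1$ give
\begin{equation}\label{eq:Y}
Y\cdot\nu=-m\sigma,\qquad Y^\top=\frac\Theta q\,(\tau+2d\,H\tau).
\end{equation}
In particular $Y\cdot\tau=\Theta$, and we have
\begin{equation}\label{eq:Ybounds}
s^2\le\frac{d\,\Theta}m\le\ve^2,\qquad m\le\Theta\le|Y|,\qquad m|\sigma|\le|Y|,\qquad |Y|^2\le\Theta\,\Delta u .
\end{equation}
The last inequality follows from $|Y|^2\le\lambda u_{XX}$. Since $1/m\le\ve$, these imply
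\begin{equation}\label{eq:lower}
(1+|Y|)(1+|\sigma|)+m\sigma^2\le C|Y|^2/m\le C\ve\,\Theta\,\Delta u .
\end{equation}

We have $Ds=d\,D\sigma+\sigma\nu$, and a direct computation gives
\begin{align*}
L(ms^2/d)&=2m\sigma Ls+2md\,|D\sigma|_u^2-m\sigma^2Ld,\\
Y\cdot LX&=Y\cdot L\tau+s\,Y\cdot L\nu-m\sigma Ls-2\langle Ds,HY\rangle_u .
\end{align*}
When we apply Lemma \ref{lem:affine}, the terms containing $Ls$ cancel. Thus
\begin{equation}\label{eq:LTheta}
L\Theta\ge2md\,|D\sigma|_u^2+m\sigma^2\cH+I+II+III+IV,
\end{equation}
where
\begin{gather*}
I=-2\tr\big((DX)^2\big)-C(1+|Y|)(1+|\dv X|)-Cm\sigma^2,\\
II=2Y\cdot L\tau,\qquad III=2s\,Y\cdot L\nu,\qquad IV=-4\langle Ds,HY\rangle_u .
\end{gather*}

By \eqref{eq:Dtau}, $\pa_iX^k=\nu^k(H\tau+Ds)_i-sH_{ki}$. Since $H\nu=0$,
\[
\tr\big((DX)^2\big)=s_\nu^2+s^2\tr(H^2),\qquad \dv X=s_\nu-s\tr H,
\]
where $s_\nu=\sigma+d\,\sigma_\nu$. The weighted bound \eqref{eq:small} gives
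\[
d^2\sigma_\nu^2\le d^2u_{\nu\nu}|D\sigma|_u^2\le\ve\,md\,|D\sigma|_u^2 .
\]
By \eqref{eq:Ybounds}, \eqref{eq:lower} and Young's inequality,
\begin{equation}\label{eq:I}
\begin{aligned}
I&\ge-4d^2\sigma_\nu^2-C|Y|\,d\,|\sigma_\nu|-C\ve\Theta\Delta u\\
&\ge-\ve^{-1}d^2\sigma_\nu^2-C\ve|Y|^2-C\ve\Theta\Delta u
\ge-md\,|D\sigma|_u^2-C\ve\Theta\Delta u .
\end{aligned}
\end{equation}

Next we apply $L$ to $|\tau|^2=|\nu|^2=1$ and $\tau\cdot\nu=0$. With \eqref{eq:Dtau}, this gives
\[
\tau\cdot L\tau=-|H\tau|_u^2,\qquad\nu\cdot L\nu\le0,\qquad
\nu\cdot L\tau=-\tau\cdot L\nu=-u^{ij}d_{ijk}\tau^k+O(1).
\]
Also $|L\tau|+|L\nu|\le C\cF$. By \eqref{eq:Y}, \eqref{eq:lower} and Lemma \ref{lem:geometry},
\begin{equation}\label{eq:II}
\begin{aligned}
II&\ge-2\Theta H(\tau,\tau)\cH-C\delta\Theta\cF-Cm|\sigma|\big(\sqrt{\cH\cF}+1\big)\\
&\ge-2\Theta H(\tau,\tau)\cH-\tfrac12m\sigma^2\cH-C\ve\Theta(\cF+\Delta u).
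\end{aligned}
\end{equation}
Here we used $m\le C\ve\Theta$. Since $s\,Y\cdot\nu\le0$ and $\nu\cdot L\nu\le0$,
\begin{equation}\label{eq:III}
III\ge2s\,Y^\top\cdot L\nu\ge-C\ve\Theta\cF .
\end{equation}
Finally, $|HY|_u=|HY^\top|_u\le C\Theta\sqrt{\cH}$ by Lemma \ref{lem:geometry}. Hence
\begin{equation}\label{eq:IV}
\begin{aligned}
|IV|&\le C\Theta\sqrt{\cH}\,\big(d\,|D\sigma|_u+|\sigma|\sqrt{\cN}\big)\\
&\le md\,|D\sigma|_u^2+\tfrac12m\sigma^2\cH+\frac{C\Theta^2}m\,(d\,\cH+\cN)\\
&\le md\,|D\sigma|_u^2+\tfrac12m\sigma^2\cH+C\Theta\big(\ve^2\cF+\ve^{-1}\cN\big).
\end{aligned}
\end{equation}
Substituting \eqref{eq:I}--\eqref{eq:IV} into \eqref{eq:LTheta}, we arrive at
\begin{equation}\label{eq:key}
\frac{L\Theta}\Theta\ge-2H(\tau,\tau)\cH-C\ve(\cF+\Delta u)-\frac C\ve\,\cN .
\end{equation}

The weight $q$ cancels the first term on the right. Indeed, $\log q=d\,\gamma$, where $\gamma$ is bounded in $C^2$ and $\gamma=2H(\tau,\tau)+O(d)$. Therefore
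\begin{equation}\label{eq:q}
\begin{aligned}
-L\log q&\ge2H(\tau,\tau)\cH-C\sqrt{\cN\cF}-C\delta\cF-C\\
&\ge2H(\tau,\tau)\cH-C\ve\cF-C\ve^{-1}\cN-C .
\end{aligned}
\end{equation}
Since $\chi'\le0$ and $\cH\ge0$, we also have $L\chi(d)\ge2\ve^{-2}\cN-C$. From $DG=0$,
\[
|D\log\Theta|_u^2\le2|D\Phi|_u^2+C\cN+C\delta^2\cF .
\]
Combining these with \eqref{eq:Phi1}, \eqref{eq:key} and \eqref{eq:q} gives
\[
0\ge LG\ge(c_0-C\ve)(\cF+\Delta u)+\Big(\frac2{\ve^2}-\frac C\ve\Big)\cN-C .
\]
This is impossible for small $\ve$, because $\Delta u\ge cM\ge c\ve^{-8}$.

\vskip4pt
\emph{Case 3:} $d(x_1)=\delta$.
\vskip4pt

Put $r=\ve^4$. Let $\log\lambda+\Phi$ attain its maximum $Q$ over $\{d\ge r\}$ at $x_2$. Since $\Theta\le\lambda$ and $q\ge1$ for unit vectors,
\begin{equation}\label{eq:case3}
G(x_1,\tau_1)\le Q+\chi(\delta)=Q-\frac a2\ve^3+\ve^4 .
\end{equation}
By \eqref{eq:size}, $\lambda(x_2)\ge cM$. So Lemma \ref{lem:weight} forces $d(x_2)=r$. Since $M\ge r^{-2}$, Theorem \ref{thm:weighted} gives, at $x_2$,
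\[
u_{\nu\nu}\le CrM\le Cr\lambda,\qquad T\ge\lambda-u_{\nu\nu}\ge(1-Cr)\lambda .
\]
Choose a unit vector $\tau_2\perp\nu(x_2)$ with $u_{\tau_2\tau_2}=T$. At $(x_2,\tau_2)$ we have
\[
d\,u_{\nu\nu}/m\le Cr,\qquad q\le1+Cr,\qquad \chi\ge-r.
\]
By \eqref{eq:compare}, $G(x_2,\tau_2)\ge Q-C\ve^4$. For small $\ve$, this contradicts \eqref{eq:case3} and the maximality of $G(x_1,\tau_1)$.

All three cases are excluded. Hence $M\le\ve^{-8}$ for a fixed small $\ve$.
\end{proof}

\subsection{The double normal derivative on $\pa\Om$}\label{Sub:normal}

We now use the barrier of Chen--Wei \cite{CW2}, with an exponential in place of $w+w^{7/5}$.

\begin{theorem}\label{thm:normal}
We have $u_{\nu\nu}\le C$ on $\pa\Om$.
\end{theorem}

\begin{proof}
In the strip $\Om_\delta$ of Theorem \ref{thm:tangential}, consider
\[
Z=\frac{e^{\beta w}-1}\beta-Nd .
\]
We choose $\beta$ large first, and then $N$ large depending on $\beta$. The constants $C$ in the next paragraph do not depend on $\beta$ or $N$. Since $w$ is bounded, $Z<0$ on $\{d=\delta\}$ for large $N$. On $\pa\Om$ we have $Z=0$.

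Suppose that $Z$ has a positive maximum. It is attained at an interior point, where
\[
Dw=N'\nu,\qquad N':=Ne^{-\beta w}.
\]
By \eqref{eq:w}, $D^2u\,\nu=N'\nu+O(1)$. So $1\le u_{\nu\nu}\le2N'$ if $N$ is large. Take an orthonormal frame containing $\nu$. By the last identity and Theorem \ref{thm:tangential}, all entries of $D^2u$ other than $u_{\nu\nu}$ are bounded. Hence each cofactor of $D^2u$ is at most $CN'$, and
\[
\cF\le CN',\qquad\cN\ge\frac1{u_{\nu\nu}}\ge\frac1{2N'} .
\]
Using \eqref{eq:w} and $Ld\le C$, we obtain
\[
0\ge e^{-\beta w}LZ=Lw+\beta(N')^2\cN-N'Ld\ge\Big(\frac\beta2-C\Big)N'.
\]
This is false for large $\beta$.

Therefore $Z\le0$ in $\Om_\delta$, and $w_\nu\le N$ on $\pa\Om$. The theorem follows from \eqref{eq:w}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:estimate}]
The gradient bound is \eqref{eq:C1}. By Theorems \ref{thm:tangential} and \ref{thm:normal}, $\lambda\le T+u_{\nu\nu}\le C$ on $\pa\Om$. The last assertion of Lemma \ref{lem:weight} then gives $\lambda\le C$ in $\Ob$.
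\end{proof}

\section{Solvability of the Neumann problem}\label{Sect3}

\subsection{Existence on convex domains}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
We follow the continuity method of \cite{LTU}. Let $u_0=\eta|x|^2$, with $\eta>0$ so small that
\[
k(x):=\frac{\det D^2u_0}{f(x,u_0,Du_0)}\le1 .
\]
For $t\in[0,1]$, consider \eqref{eq:main} with the data
\[
f_t=\big(t+(1-t)k(x)\big)f,\qquad
\varphi_t=\varphi(x,z)+(1-t)\big((u_0)_\nu-\varphi(x,u_0)\big).
\]
They satisfy \eqref{eq:hyp} and $f_t\le f$, and $f_t$ is nondecreasing in $z$. The function $u_0$ is a solution for $t=0$.

\emph{Step 1:} Convex solutions $u$ are bounded uniformly in $t$.

The maximum of $u$ is attained on $\pa\Om$, and there $\varphi_t(x,u)=u_\nu\le0$. By \eqref{eq:hyp}, $u\le z_0$ for some $z_0$ independent of $t$. Take $g,h$ from \eqref{eq:structure} with $z=z_0$, and choose $\rho$ such that $\int_{|p|<\rho}h>\int_\Om g$. Since
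\[
\int_{Du(\Om)}h=\int_\Om h(Du)\det D^2u\le\int_\Om g,
\]
there is $p\notin Du(\Om)$ with $|p|<\rho$. The minimum of $u-p\cdot x$ is then attained at some $y\in\pa\Om$, where $\varphi_t(y,u(y))\ge-\rho$. This bounds $u(y)$ from below, and hence also $\inf u$.

\emph{Step 2:} By Theorem \ref{thm:estimate}, smooth convex solutions are uniformly bounded in $C^2(\Ob)$. So the concave equation $\log\det D^2u=\log f_t$ is uniformly elliptic along them. The estimate of Lieberman--Trudinger \cite{LT} for concave uniformly elliptic equations with oblique boundary conditions gives a uniform bound in $C^{2,\alpha}(\Ob)$. Schauder theory then bounds all higher derivatives. Thus the set of $t$ for which a smooth convex solution exists is closed.

Since $f_z\ge0$ and $\varphi_z\ge a$, the linearized problem is uniquely solvable \cite[Theorem 6.31]{GT}. So this set is also open, and it contains $t=1$. Uniqueness follows from the maximum principle for the difference of two solutions.
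\end{proof}

\subsection{Nonexistence}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(i) As $\Om$ is not convex, its second fundamental form $H$ has a negative eigenvalue at some $x_0\in\pa\Om$. Choose a smooth $\zeta\ge0$ on $\pa\Om$ that equals $1$ near $x_0$ and is supported where $H$ has a negative eigenvalue. Let $\varphi=-A\zeta$ with $A>0$, and suppose that $u$ is a solution. Along a unit speed geodesic $\gamma$ of $\pa\Om$,
\begin{equation}\label{eq:geodesic}
(u\circ\gamma)''=D^2u(\gamma',\gamma')+H(\gamma',\gamma')u_\nu>H(\gamma',\gamma')u_\nu .
\end{equation}

The maximum of $u$ is attained at some $y\in\pa\Om$, where $u_\nu\le0$. By \eqref{eq:geodesic}, $H$ is positive definite at $y$. So $\zeta(y)=0$ and $u(y)=u_\nu(y)\le0$. The minimum of $u-|x|^2$ is also attained on $\pa\Om$, because $\det D^2u<2^n$. At that point $u\ge u_\nu\ge2x\cdot\nu$. Hence $-C_0\le u\le0$, with $C_0$ depending only on $\Om$.

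It follows that $u_\nu\le-A$ near $x_0$. On a fixed short geodesic through $x_0$ in a direction of negative curvature, \eqref{eq:geodesic} gives $(u\circ\gamma)''\ge\kappa A$, with $\kappa>0$ independent of $A$. For large $A$ this contradicts the bound for $u$.

(ii) We compare with a Lipschitz function of Pogorelov type, in the form used by Caffarelli \cite{Ca}. Lyu \cite{Ly} recently used singular solutions to give counterexamples for the $k$-Hessian Neumann problem on nonconvex domains.

Note that $|x_n|\le1$ on $\Ob$. Write $x=(x',x_n)$ and $r=|x'|$, and let
\[
U=r+r^2(4+x_n^2).
\]
For $r>0$ we have $D^2U>0$ and, since $n\ge4$,
\[
\det D^2U=\Big(\frac1r+8+2x_n^2\Big)^{n-2}r^2\,(16-12x_n^2)\ge4 .
\]
The axis $\{r=0\}$ meets $\pa\Om$ only at $\pm e_n$, and $U_\nu=-2r^2$ on $\pa\Om$ near these points. So $\varphi:=U_\nu$ is smooth on $\pa\Om$, and $\varphi(\pm e_n)=0$.

Suppose that $(u,\mu)$ is a solution. The maximum of $U-u$ over $\Ob$ is not attained on the axis, since $U$ has a conical singularity in $x'$ there. It is not attained at any other interior point, since $\det D^2U>\det D^2u$. So it is attained at a boundary point off the axis, where $0\ge(U-u)_\nu=-\mu$. On the other hand,
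\[
2\mu=u_\nu(e_n)+u_\nu(-e_n)=-\int_{-1}^1u_{nn}(0,s)\,ds<0 .
\]
This is a contradiction.
\end{proof}

\end{document}
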